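\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dis}{\mathtt{dis}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\base}{\mathrm{base}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\sm}{\mathrm{small}}
\newcommand{\spr}{\mathrm{spr}}
\newcommand{\Ins}{\textsc{Insert}}
\newcommand{\Find}{\textsc{Find}}
\newcommand{\Open}{\textsc{Open}}
\newcommand{\Chk}{\textsc{Check}}
\newcommand{\Win}{\textsc{Window}}
\newcommand{\Adv}{\textsc{Advance}}
\SetKwProg{Fn}{Function}{:}{}
\DontPrintSemicolon

\title{Directed Shortest Paths in Linear Time per Source}
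\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a directed graph with $m$ edges and real non-negative weights can be preprocessed in $m^{1+o(1)}$ time so that single-source shortest paths from any source then take $O(m)$ worst-case time. Both phases are deterministic and only compare and add weights. Hence $k$ sources cost $O(km+m^{1+o(1)})$, whereas the algorithm of [Duan, Mao, Shu, Yin 2026] spends about $m\sqrt{\log n}$ on each. In sparse directed graphs, linear time per source was known only when all $n$ sources are solved together [Kawarabayashi, Kohara, Masuda 2026], or for integer weights after $O(m\sqrt n\log n)$ preprocessing [Orlin, V\'egh 2020].
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges and real non-negative edge weights. The single-source shortest path (SSSP) problem asks for the distances from a source $s$ to all vertices. We use the \emph{comparison-addition} model, where weights are opaque numbers that can be added and compared. The central question about the problem is whether linear time suffices.

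Dijkstra's algorithm \cite{Dij59} with Fibonacci heaps \cite{FT87} takes $O(m+n\log n)$ time, which is optimal if the vertices must be listed by distance \cite{HHRTT24}. Duan, Mao, Mao, Shu and Yin \cite{DMMSY25} computed the distances alone in $O(m\log^{2/3}n)$ time. Duan, Mao, Shu and Yin \cite{DMSY26} lowered this to $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$, and Grishin and Zabokritskiy \cite{GZ26} reached $O(n\sqrt{\log n}(\log\log n)^{1/4})$ for $m=O(n)$. All these algorithms pay their superlinear term again for every new source. Two results avoid this in special situations. For integer weights on the word RAM, Orlin and V\'egh \cite{OV20} spend $O(m)$ time per source after $O(m\sqrt n\log n)$ preprocessing. For real weights, Kawarabayashi, Kohara and Masuda \cite{KKM26} solve all $n$ sources in $O(mn)$ time and $O(n^2+m)$ space, by running the $n$ searches together and passing information among them.

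We prove that the superlinear cost needs to be paid only once per graph.

\begin{theorem}\label{thm:main}
In the comparison-addition model, a directed graph with real non-negative edge weights can be preprocessed in deterministic $m^{1+o(1)}$ time into a structure of size $O(m)$. Using this structure, the distances and a shortest path tree from any source are computed in deterministic $O(m)$ worst-case time.
\end{theorem}

Thus $k$ sources, given one at a time, take $O(km+m^{1+o(1)})$ time. For $k\ge m^{\varepsilon}$ with any fixed $\varepsilon>0$ this is $O(km)$, which is the size of the output when $m=O(n)$. To our knowledge, no such bound was known for sparse real-weighted directed graphs with any $k=o(n)$. The case $k=n$ recovers the time bound of \cite{KKM26}, and the integer case shortens the preprocessing of \cite{OV20}.

The theorem does not settle the question for one source in a graph seen for the first time. There the preprocessing dominates, and the single-source algorithms above remain faster.

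\subsection{Technical Overview}

Thorup's linear-time algorithm for undirected graphs with integer weights \cite{Tho99} rests on two facts. First, if every edge on the boundary of a vertex set weighs at least $R$, the set can be processed on its own over a range of distances of width $R$. Second, the distances of the two ends of an edge differ by at most its weight. The first fact also holds in directed graphs, but the second does not.

Orlin and V\'egh \cite{OV20} had the idea of using vertex potentials to make a directed graph resemble an undirected one. After their reweighting, every edge lies on a cycle of edges that are not much heavier. This bounds the number of buckets in Thorup's algorithm, but placing vertices in buckets is free only on the word RAM. Consider a path of $n$ unit edges from $b$ to $a$, and $n$ vertices $x_i$ with unit edges $(a,x_i)$ and $(x_i,b)$. This graph is perfectly balanced in their sense. Yet heavy edges from a source can give the $x_i$ arbitrary distances in a range of length $n$, and buckets of unit width would then sort them.

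We choose a different reweighting, namely the one that maximizes $\sum_e\log c_e$ over the new weights $c$. This is the analytic center known from interior point methods \cite{Son86}. At the maximum, the numbers $1/c_e$ form a circulation. So for the distances $\dis$ from any source, the terms $(\dis(v)-\dis(u))/c_{uv}$ sum to zero. Each term is at most $1$, and therefore
\[
\sum_{(u,v)\in E}\frac{|\dis(v)-\dis(u)|}{c_{uv}}\le 2m .
\]
The second fact now holds \emph{on average}, for all sources at once. In the example, the edges at the $x_i$ receive weight about $n/3$, and nothing has to be sorted. We obtain such an inequality, with a larger constant, from one integer minimum-cost flow computation, however widely the real weights are spread.

The query algorithm only needs this average bound. It groups the vertices into a binary tree of clusters, and opens a cluster when the search comes near its smallest label. A cluster whose distances are far apart takes more time, which we charge to the sum above. This is in the spirit of \cite{DMSY26}, where work is charged to spanning tree edges whose ends fall in different distance ranges.

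It remains to maintain the smallest label of each unopened cluster. The usual split-findmin structure \cite{Gab85,PR05} would cost an inverse-Ackermann factor. We keep only approximate minima. A label that is much larger than a nearby label is \emph{parked} and ignored, since it will usually be overwritten before it matters. If it does come to matter, then its cluster has very unequal distances, and the same sum pays for bringing it back.

\subsection{Related Works}

Thorup's component hierarchy builds on a settling rule of Dinitz \cite{Din78}, and Hagerup \cite{Hag00} extended it to directed graphs. For undirected graphs with real weights, Pettie and Ramachandran \cite{PR05} spend $O(m\log\alpha(m,n))$ time per source after near-linear preprocessing. Our clusters follow their idea of grouping vertices by total spanning tree weight, and our schedule is a hierarchical timing wheel \cite{VL87}. Pettie \cite{Pet04} solved directed all-pairs shortest paths in $O(mn+n^2\log\log n)$ time. He also proved that directed hierarchy algorithms need $\Omega(n\log n)$ time per source in the worst case. As noted in \cite{OV20}, that bound does not apply once the weights may be changed by potentials.

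Without preprocessing, undirected real-weighted SSSP was brought below the sorting bound in \cite{DMSY23}, and the expected time is now $O(m+n\log\log\log n)$ \cite{GH26}. Directed graphs with integer weights take $O(m+n\log\log n)$ time \cite{Tho04}. Real weights that may be negative can be handled in randomized $m^{1+o(1)}$ time \cite{HLLZ26}. One such run yields a potential that makes all weights non-negative, after which Theorem~\ref{thm:main} applies.

\section{Preliminaries}

The weight of an edge $e$ is $w_e$. Logarithms have base two. We assume that there are no isolated vertices, so $n\le 2m$.

\subsection{Normalizing the Graph}

If all weights are zero, a graph search solves the problem. Otherwise we contract every strongly connected component of the zero-weight edges and delete loops. If more than one vertex remains, we add a cycle through all vertices. Each of its edges weighs twice the total input weight, so a vertex is unreachable in the input exactly when its new distance is at least this number. Given the distances, a search along the tight input edges finds a shortest path tree in $O(m)$ time.

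From now on $G$ is strongly connected, has no zero-weight cycle, and has $2\le n\le m$. Let $N$ be the least power of two with $N\ge m$.

\subsection{Comparison-Addition Model}

Adding or comparing two reals takes unit time. Subtraction is simulated by storing each number as a difference of two sums \cite{PR05}. By repeated doubling, $O(\log m)$ operations suffice to multiply a real by an $O(\log m)$-bit integer, or to find $\lfloor x/y\rfloor$ when it has $O(\log m)$ bits. The preprocessing will divide by a few fixed powers of two of size $m^{O(1)}$. This is shorthand for multiplying all other quantities by them, which does not change shortest paths. As usual, indices and counters occupy words of $O(\log m)$ bits.

\subsection{Reweighting and Centered Weights}

For $y:V\to\mathbb R$ and $e=(u,v)$, put $\nabla y(e)=y(u)-y(v)$. A \emph{reweighting} of a weight vector $a$ is a \emph{non-negative} vector $a+\nabla y$. It has the same shortest paths and the same cycle weights as $a$. We call positive weights $c$ \emph{$\kappa$-centered} if
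\[
\sum_{e\in E} b_e/c_e\le\kappa m\qquad\text{for every reweighting $b$ of $c$.}
\]

\begin{observation}\label{obs:avg}
Let $c$ be $\kappa$-centered, and let $\dis$ give the distances under $c$ from any source. Then $\sum_e|\nabla\dis(e)|/c_e\le(\kappa+1)m$.
\end{observation}

Indeed, $b=c+\nabla\dis$ is a reweighting, and $|\nabla\dis(e)|\le b_e+c_e$.

\subsection{Subroutines from Earlier Work}

Besides Fibonacci heaps \cite{FT87} and constant-time lowest common ancestors \cite{HT84}, we use the following deterministic algorithms.

\begin{theorem}[\cite{Tar83}]\label{thm:scc}
Insert the edges of a strongly connected graph one at a time in a given order. Whenever an insertion merges strongly connected components, create a node with these components as its children. The resulting tree, and the edge creating each node, can be computed in $O(m\log m)$ time.
\end{theorem}

\begin{theorem}[\cite{BCK23,HJS25}]\label{thm:flow}
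Consider a network with $M$ arcs whose costs and capacities are integers of absolute value $M^{O(1)}$. An integral minimum-cost circulation can be computed in $M^{1+o(1)}$ time \cite{BCK23}. If there is no cycle of negative cost, the distances from a given vertex can be computed in $M^{1+o(1)}$ time \cite{HJS25}.
\end{theorem}

\section{The Main Result}

Theorem~\ref{thm:main} follows from two lemmas.

\begin{lemma}[Centering]\label{lem:center}
A $48$-centered reweighting of a positive multiple of $w$ can be computed in $m^{1+o(1)}$ time.
\end{lemma}

\begin{lemma}[Linear-time queries]\label{lem:query}
Given $O(1)$-centered weights $c$, we can build in $O(m\log m)$ time a structure of size $O(m)$, from which a shortest path tree for any source is computed in $O(m)$ time.
\end{lemma}

We apply the second lemma to the weights from the first. Its tree is also a shortest path tree for $w$, and summing $w$ along the tree gives the distances. Section~\ref{sec:center} proves Lemma~\ref{lem:center}. The rest of this section proves Lemma~\ref{lem:query}.

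\begin{remark}
An undirected graph with positive weights, viewed as a bidirected graph, is already $1$-centered. So for undirected graphs the preprocessing takes only $O(m\log m)$ time.
\end{remark}

\subsection{Finding Centered Weights}\label{sec:center}

We first balance the weights up to a polynomial factor. A lemma of this kind appears in \cite{OV20}; a short proof is in Appendix~\ref{app:rough}.

\begin{lemma}[Rough balancing]\label{lem:rough}
In $O(m\log m)$ time we can compute a positive reweighting $a$ of $2Nw$ such that every edge $e$ lies on a simple cycle whose edges weigh at most $3Na_e$ each.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:center}]
Let $H=16N^4$ and $P=H^3$. We split the edges into classes by $a$. Let $\rho_1$ be the least weight, and let $\rho_{k+1}$ be the least weight that is at least $H\rho_k$. Class $E_k$ consists of the $m_k$ edges with $\rho_k\le a_e<H\rho_k$. Its \emph{unit} is $\delta_k=\rho_k/H$, so $\delta_{k+1}\ge H\delta_k$.

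\paragraph{One network per class.}
Call $e$ \emph{light} for $k$ if $a_e<\delta_k$, \emph{heavy} if $a_e>H^5\delta_k$, and \emph{medium} otherwise. Each edge is medium for at most six values of $k$. The graph $G_k$ is obtained by contracting the connected components of the light edges, ignoring directions, and then deleting the heavy edges and isolated vertices. A medium edge gets the integer weight $\hat a_e=\lfloor a_e/\delta_k\rfloor\ge1$. The edges of $E_k$ are medium and have $\hat a_e\ge H$.

We approximate a logarithmic cost by parallel arcs, as is standard for convex costs \cite{AMO93}:
\begin{itemize}
\item every medium edge $e$ gives a \emph{plain} arc of cost $\hat a_e$ and capacity $2PN$;
\item every $e\in E_k$ also gives, for $0\le i\le\log P$, a \emph{bonus} arc of cost $\hat a_e-P/2^i$ and capacity $2^i$.
\end{itemize}
Apply Theorem~\ref{thm:flow} to the disjoint union of these networks, which has $O(m\log m)$ arcs. First find an integral minimum-cost circulation. Then find the distances in its residual graph from a new vertex that has arcs of cost zero to all others. Let $y_k$ be these distances on $G_k$. Extend $y_k$ to $V$, constant on each contracted component and zero on the deleted ones. The output is
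\[
c=a+\frac18\sum_k\delta_k\nabla y_k .
\]
The contracted components of all the $G_k$ form a laminar family. We record $\delta_ky_k$ at each component and sum from the top down. So the work outside Theorem~\ref{thm:flow} is $O(m\log m)$.

\paragraph{What optimality gives.}
Fix $k$. For a medium edge $e$, let $f_e$ be the total flow on its arcs, and put $\hat c_e=\hat a_e+\nabla y_k(e)$. Decompose the circulation into simple cycles. No cycle has positive cost, so each contains a bonus arc. The bonus capacities sum to less than $2PN$, so no plain arc is saturated. All residual arcs have non-negative reduced cost under $y_k$, which gives three facts:
\begin{itemize}
\item $\hat c_e\ge0$, and the plain arc of $e$ is empty if $\hat c_e>0$;
\item bonus arc $i$ of $e$ is empty if $\hat c_e>P/2^i$;
\item bonus arc $i$ of $e$ is saturated if $\hat c_e<P/2^i$.
\end{itemize}
By the first two, $f_e\hat c_e\le2P$ for $e\in E_k$, and $f_e\hat c_e=0$ for the other medium edges. Since $f$ is a circulation,
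\begin{equation}\label{eq:cost}
\sum_ef_e\hat a_e=\sum_ef_e\hat c_e\le2Pm_k .
\end{equation}
Every cycle of the decomposition has at most $N$ arcs and uses an edge of $E_k$. Hence
\begin{equation}\label{eq:flow}
\sum_ef_e\le N\sum_{e\in E_k}f_e\le 2NPm_k/H .
\end{equation}
By \eqref{eq:cost} and integrality, an edge that carries flow has $\hat a_e\le2PN$. So every residual arc costs at least $-2PN$, and
\begin{equation}\label{eq:range}
-H^4\le-2PN^2\le y_k\le0 .
\end{equation}

Let $e\in E_k$. Its cycle from Lemma~\ref{lem:rough} has no heavy edge, so it becomes a closed walk in $G_k$ of $\hat a$-weight at most $3N^2H^2<P$. Thus $\hat c_e+1\le P$. Take the largest $i$ with $2^i(\hat c_e+1)\le P$. Bonus arc $i$ is saturated, so
\begin{equation}\label{eq:lower}
f_e(\hat c_e+1)\ge P/2\qquad(e\in E_k).
\end{equation}

\paragraph{Bounding an arbitrary reweighting.}
Let $b=a+\nabla y$ be any reweighting. Since $b_e$ is at most the weight of any cycle through $e$, we have $b_e\le3N^2a_e$. So $|\nabla y(e)|\le3N^2\delta_k$ on light edges, and $y$ varies by at most $3N^3\delta_k$ within a contracted component. As $f$ is a circulation in $G_k$, it follows that $\sum_ef_e\nabla y(e)\le6N^3\delta_k\sum_ef_e$. With $a_e\le\delta_k(\hat a_e+1)$, \eqref{eq:cost} and \eqref{eq:flow}, we get
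\[
\sum_ef_eb_e\le\delta_k\Bigl(2Pm_k+7N^3\sum_ef_e\Bigr)\le3Pm_k\delta_k .
\]
All terms on the left are non-negative. So \eqref{eq:lower} yields
\begin{equation}\label{eq:class}
\sum_{e\in E_k}\frac{b_e}{\delta_k(\hat c_e+1)}\le6m_k .
\end{equation}

\paragraph{Combining the classes.}
Let $e\in E_k$, and consider the terms $\delta_j\nabla y_j(e)$ in the definition of $c_e$. The term is zero if $e$ is light for $j$. By \eqref{eq:range}, the terms for which $e$ is heavy sum to at least $-2a_e/H\ge-a_e$. Each of the at most six remaining terms is at least $-a_e$, and the one with $j=k$ is at least $\delta_k\hat c_e-a_e$. Therefore
\[
c_e\ge\frac{a_e+\delta_k\hat c_e}{8}\ge\frac{\delta_k(\hat c_e+1)}{8}>0 .
\]
The vectors $a$ and $c$ have the same reweightings. Summing \eqref{eq:class} over $k$ gives $\sum_eb_e/c_e\le48m$ for each of them.
\end{proof}

\subsection{The Cluster Tree}

From now on all weights and distances refer to the centered weights $c$. We first replace the graph by a path. The next lemma is proved in Appendix~\ref{app:order}.

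\begin{lemma}[Linear order]\label{lem:order}
In $O(m\log m)$ time we can order the vertices as $v_1,\dots,v_n$ and give each \emph{link} $\{v_i,v_{i+1}\}$ a weight $\lambda_i>0$ such that:
\begin{enumerate}
\item every edge between $\{v_1,\dots,v_i\}$ and $\{v_{i+1},\dots,v_n\}$, in either direction, weighs at least $\lambda_i$;
\item for every $z:V\to\mathbb R$, we have $\sum_i|z(v_{i+1})-z(v_i)|/\lambda_i\le12\sum_e|\nabla z(e)|/c_e$.
\end{enumerate}
\end{lemma}

\emph{Clusters} are intervals of this order, merged level by level. Level $\ell$ has a \emph{width} $R_\ell$, where $R_{-1}=0$ and $R_0=\min_i\lambda_i/4$. We start from singletons, for which we set $\tp=-1$. For $\ell=0,1,\dots$ we do the following.
\begin{enumerate}
\item Call link $i$ \emph{present} if $\lambda_i\le4R_\ell$, and call a cluster $Y$ \emph{ready} if $\tp(Y)\le\ell$. Choose a maximal matching of pairs of ready clusters joined by a present link, and merge each pair. For a new cluster $Y$, let $\sm(Y)$ be its smaller child, breaking ties arbitrarily. Set
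\[
x_Y=|\sm(Y)|,\qquad\base(Y)=\ell,\qquad\tp(Y)=\ell+4+\lceil\log x_Y\rceil .
\]
\item If some current cluster is not ready, set $R_{\ell+1}=2R_\ell$. Otherwise stop if only one cluster is left. If several are left, set $R_{\ell+1}=\max\{2R_\ell,\lambda/4\}$, where $\lambda$ is the least weight of a link between two of them.
\end{enumerate}

This builds a binary tree whose root is $V$. A cluster with children is \emph{internal}. For a cluster $Z\ne V$, let $p(Z)$ be the first level at which a link on its boundary is present, and put $\low(Z)=\max\{\tp(Z),p(Z)\}$. We call $Z$ \emph{separated} if $p(Z)>\tp(Z)$. All singletons are separated. For a fixed source, the \emph{spread} of a cluster is $\spr(Y)=\max_Y\dis-\min_Y\dis$.

\begin{lemma}[Cluster tree]\label{lem:tree}
The tree has $O(n)$ levels, is built in $O(n\log n)$ time, and has these properties.
\begin{enumerate}
\item If $Z$ has parent $Y$, then $\low(Z)\le\base(Y)$, and $R_{\ell+1}=2R_\ell$ for $\low(Z)\le\ell<\tp(Y)$.
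\item If $Z$ is separated, every edge with exactly one end in $Z$ weighs more than $2R_{\low(Z)}$.
\item The sum of $\tp(Y)-\low(Z)$ over all clusters $Z$ with parent $Y$ is $O(n)$.
\item For every source, $\sum_{Y\ \mathrm{internal}}\spr(Y)/R_{\base(Y)}=O(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At level $\base(Y)$, the cluster $Z$ is ready and has a present boundary link, so $\low(Z)\le\base(Y)$. For $\low(Z)\le\ell<\base(Y)$, it is ready, has a present boundary link, and is unmatched. By maximality, the cluster across that link is not ready after step 1. For $\base(Y)\le\ell<\tp(Y)$, the cluster $Y$ itself is not ready. In both cases the width doubles.

(2) Suppose link $i$ first becomes present at level $\ell$. If $\ell>0$ and $R_\ell=2R_{\ell-1}$, then $\lambda_i>4R_{\ell-1}=2R_\ell$. Otherwise $\lambda_i=4R_\ell$ by the choice of $R_\ell$. So every boundary link of $Z$ weighs more than $2R_{p(Z)}$, and Lemma~\ref{lem:order}(1) applies.

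(3) Fewer than $n/2^j$ clusters have two children that both contain more than $2^j$ vertices. Hence $\sum_Y\lceil\log x_Y\rceil\le2n$, and there are $O(n)$ pairs $(Y,\ell)$ with $\base(Y)\le\ell<\tp(Y)$. The proof of (1) assigns to each level counted for $Z$ such a pair, whose cluster is the parent or a neighbor of $Z$. Each pair is used at most four times.

Every level except the last has such a pair, or is followed by a level that has one. So there are $O(n)$ levels. After step 1, every present link between clusters is next to a cluster that is not ready. Thus, once the links are sorted, the construction takes $O(n)$ time.

(4) The spread of $Y$ is at most the sum of $|\dis(v_{i+1})-\dis(v_i)|$ over the links inside $Y$. The clusters containing link $i$ have distinct base levels, all of width at least $\lambda_i/4$. Widths at least double from level to level, so these clusters have $\sum1/R_{\base(Y)}\le8/\lambda_i$. Now apply Lemma~\ref{lem:order}(2) and Observation~\ref{obs:avg}.
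\end{proof}

\subsection{Data Structure}

A query keeps a label $d[v]\ge\dis(v)$ for each vertex, and labels never increase. It \emph{opens} internal clusters from the root downwards. A cluster is \emph{closed} if it is not open but all its proper ancestors are. The closed clusters partition $V$.

Each vertex with a finite label is either \emph{active} or \emph{parked at} an internal cluster. Let $\beta(Y)$ be the least label that any vertex had when it was parked at $Y$, or $\infty$ if there was none.

\begin{lemma}[Data structure]\label{lem:ds}
Any sequence of $t$ of the following operations takes $O(m+t)$ time.
\begin{description}
\item[$\Find(v)$] returns the closed cluster containing $v$.
\item[$\Open(Y)$] opens a closed internal cluster.
\item[$\Ins(v)$] must be called whenever $d[v]$ decreases, and may also be called on a parked vertex. It makes $v$ active, and may then park active vertices of $Z=\Find(v)$, possibly $v$ itself. A vertex $u$ is parked at $Y$ only if $Y\subseteq Z$, $u\in\sm(Y)$, and some $u'\in Y$ has $d[u]>d[u']+R_{\tp(Y)-1}$.
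\item[$q(Z)$] returns, for a closed cluster $Z$, either $\infty$ or the label of a vertex of $Z$. Every active $v\in Z$ has $d[v]\ge q(Z)-R_{\tp(Z)}$. The value changes only when a vertex of $Z$ is inserted.
\end{description}
\end{lemma}

We prove Lemma~\ref{lem:ds} in Appendix~\ref{app:ds}.

\subsection{The Query Algorithm}

To \emph{settle} a vertex is to declare its label final and relax its outgoing edges. A cluster is \emph{finished} when all its vertices are settled.

The root and every separated internal cluster head a \emph{region}, which has its own clock and its own set of \emph{items}. To \emph{expand} an internal cluster $Y$, we call $\Open(Y)$ and create three items at level $\tp(Y)$. They belong to the region of the smallest head containing $Y$, which may be $Y$ itself. The three items are:
\begin{itemize}
\item each child $Z$ of $Y$, with \emph{key} $q(Z)$ and \emph{floor} $\low(Z)$;
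\item the \emph{bag} of $Y$, with key $\beta(Y)$ and floor $\base(Y)+1$. This key no longer changes, as $Y$ is open.
\end{itemize}
Items move down one level at a time, and never below their floors. A separated cluster at its floor is \emph{resting}. To \emph{start} a head $X$ at time $\tau$, we set its clock $\tau_X$ to $\tau$ and expand it. A started cluster remains a resting item of the enclosing region until it is finished.

The call $\Win(X,\ell,a)$ of Algorithm~\ref{alg:query} handles the distances in $[a,a+R_\ell)$ inside $X$. A call is \emph{live} until it returns. The live calls of a region occupy consecutive levels from $\tp(X)$ downwards. An item at level $\ell$ is \emph{due} if its region has a live call $\Win(X,\ell,a)$ and its key is less than $a+2R_\ell$. A due item moves down. At its floor, a due cluster that is not separated is expanded, and a due bag is \emph{released}. Resting clusters are handled only by the second loop of $\Win$.

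\begin{algorithm}[t]
\caption{Shortest paths from $s$}\label{alg:query}
Set $d[s]\gets0$ and all other labels to $\infty$; $\Ins(s)$\;
Start the root $V$ at time $0$; $\Adv(V,\infty)$\;
\Fn{$\Adv(X,b)$}{
 \While{$X$ is not finished and $\tau_X<b$}{
  $\Win(X,\tp(X),\tau_X)$; $\tau_X\gets\tau_X+R_{\tp(X)}$\;}
}
\Fn{$\Win(X,\ell,a)$}{
 \lForAll{items $I$ of $X$ now at level $\ell$}{$\Chk(I)$}
 \ForAll{resting items $Z$ of $X$ now at level $\ell$}{
  \If{$Z$ is not started and $q(Z)<a+2R_\ell$}{
   \eIf{$Z=\{u\}$}{
    Mark $u$ as settled\;
    \ForAll{edges $(u,v)$ with $d[u]+c_{uv}<d[v]$}{
     $d[v]\gets d[u]+c_{uv}$; make $u$ the parent of $v$\;
     $\Ins(v)$; $\Chk(\Find(v))$\;}
   }{Start $Z$ at time $q(Z)-R_{\tp(Z)}$\;}
  }
  \lIf{$Z$ is started}{$\Adv(Z,a+R_\ell)$}
  \lIf{$Z$ is finished}{delete the item $Z$}
 }
 \lIf{$X$ has an item below level $\ell$}{$\Win(X,\ell-1,a)$}
 \lIf{$X$ has an item below level $\ell$}{$\Win(X,\ell-1,a+R_{\ell-1})$}
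}
\Fn{$\Chk(I)$}{
 \lIf{$I$ has been deleted or is resting}{\Return}
 \lIf{$I$ is the bag of a finished cluster}{delete $I$ and \Return}
 \lWhile{$I$ is above its floor and due}{move $I$ down one level}
 \lIf{$I$ is resting or not due}{\Return}
 Delete the item $I$\;
 \eIf{$I$ is a cluster}{Expand $I$, and call $\Chk$ on the three new items\;}{
  \lForAll{$v\in\sm(Y)$ parked at $Y$, where $I$ is the bag of $Y$}{$\Ins(v)$; $\Chk(\Find(v))$}}
}
\end{algorithm}

\subsection{Observations on the Algorithm}

By Lemma~\ref{lem:tree}(1), widths double exactly across the levels used by one region. So the two recursive calls split a window into halves. If $\Win(X,\ell',a')$ encloses $\Win(X,\ell,a)$, or is the same call, then
\begin{equation}\label{eq:nest}
a+R_\ell\le a'+R_{\ell'}\qquad\text{and}\qquad a+2R_\ell\le a'+2R_{\ell'} .
\end{equation}
The procedure $\Chk$ never settles a vertex and never calls $\Win$. The next two observations hold whenever no $\Chk$ is in progress or about to follow an insertion.

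\begin{observation}\label{obs:safe}
If a live call $\Win(X,\ell,a)$ has completed its first loop, then every item of $X$ at level $\ell$ that is not resting has key at least $a+2R_\ell$.
\end{observation}

\begin{proof}
The first loop checks the items at level $\ell$. An item that reaches this level later is created or moved there by $\Chk$, which tests it against the live call. Every insertion that could change a key is followed by a check of that item. After a check, the item is deleted, resting, or not due.
\end{proof}

\begin{observation}\label{obs:cover}
Let $v$ be unsettled with a finite label, and let $Z=\Find(v)$. Then either $d[v]\ge q(Z)-R_{\tp(Z)}$, or $d[v]\ge\beta(Y)$ for a proper ancestor $Y$ of $Z$ whose bag is still an item.
\end{observation}

\begin{proof}
Take a counterexample $v$ with the least label. It is not active, so it is parked at some $Y$, and its label has not changed since then.

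Suppose $Y$ is open. Nothing is parked at a cluster after it opens, so the bag of $Y$ has not been released. Also $Y$ is not finished. Thus the bag is still an item, and $d[v]\ge\beta(Y)$.

Otherwise $Y\subseteq Z$, and some $u'\in Y$ has a smaller label than $v$. It is unsettled, since it lies in the closed internal cluster $Z$. So it satisfies one of the two bounds, and then so does $v$.
\end{proof}

\subsection{Correctness Analysis of the Query}

Say that a set $U$ is \emph{fed up to $b$} if the tail $u$ is settled for every edge $(u,v)$ with $u\notin U$, $v\in U$ and $\dis(u)+c_{uv}<b$. Suppose all settled labels are correct. Since weights are positive, we then have:
\begin{quote}
$(*)$ Let $U$ be fed up to $b$, and let $v$ be an unsettled vertex of $U$ with the least distance. If $\dis(v)<b$, then $d[v]=\dis(v)$.
\end{quote}
Indeed, either $v=s$, or the predecessor of $v$ on a shortest path is settled.

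\begin{lemma}[Correctness]\label{lem:correct}
Every vertex is settled with its correct label. When a call $\Win(X,\ell,a)$ begins:
\begin{enumerate}
\item[(a)] all vertices of $X$ with distance less than $a$ are settled;
\item[(b)] $X$ is fed up to $a+2R_\ell$;
\item[(c)] every remaining bag of a proper ancestor of $X$ has key at least $a+2R_\ell$.
\end{enumerate}
When it returns, all vertices of $X$ with distance less than $a+R_\ell$ are settled.
\end{lemma}

\begin{proof}
We use induction over the course of the execution. For the calls made by $\Adv(V,\infty)$, conditions (b) and (c) are vacuous. Condition (a) is trivial for the first of them, and follows from the previous call for the others.

Consider a call that begins with (a)--(c), and put $b=a+2R_\ell$. These conditions stay true during the call. Once the first loop is over, Observation~\ref{obs:safe} and \eqref{eq:nest} give two facts.
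\begin{enumerate}
\item[(i)] Every bag of $X$'s region at a level $\ell'\ge\ell$ has key at least $b$.
\item[(ii)] Every cluster item $Z'$ of $X$ at a level $\ell'\ge\ell$ that is not resting has $q(Z')-R_{\tp(Z')}\ge a+R_\ell$. Here we use $\tp(Z')\le\ell'$.
\end{enumerate}
Call the maximal separated clusters strictly inside $X$ its \emph{members}. They partition $X$.

\paragraph{The second loop.}
We claim that after this loop, every member $Z$ with $\low(Z)=\ell$ has no unsettled vertex with distance less than $a+R_\ell$.

First, $Z$ is fed up to $b$. For tails outside $X$ this is (b). An edge from $u\in X\setminus Z$ into $Z$ weighs more than $2R_\ell$ by Lemma~\ref{lem:tree}(2). So $\dis(u)+c_{uv}<b$ implies $\dis(u)<a$, and (a) applies.

Second, every bag of a proper ancestor $Y$ of $Z$ has key at least $b$. If $Y$ strictly contains $X$, this is (c). Otherwise the level of the bag exceeds $\base(Y)\ge\ell$, and (i) applies.

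Now suppose $Z$ is neither started nor finished. Let $Z'\supseteq Z$ be the closed cluster containing it. By $(*)$ and Observation~\ref{obs:cover},
\begin{equation}\label{eq:min}
\min_Z\dis\ \ge\ \min\{b,\ q(Z')-R_{\tp(Z')}\} .
\end{equation}
We distinguish the following cases.
\begin{itemize}
\item $Z$ is not resting when the second loop begins. Then $Z'$ is an item above level $\ell$ that is not resting. The claim follows from (ii) and \eqref{eq:min}.
\item $Z$ is resting and $q(Z)\ge b$ at its turn. Then \eqref{eq:min} gives $\min_Z\dis\ge a+R_\ell$.
\item $Z=\{u\}$ is resting and $q(Z)<b$ at its turn. Then $\dis(u)\le d[u]<b$. So $(*)$ shows that $u$ is settled with its correct label.
\item $Z$ is internal and resting, and $q(Z)<b$ at its turn. Then \eqref{eq:min} shows that no vertex of $Z$ has distance less than the starting time $q(Z)-R_{\tp(Z)}$.
\end{itemize}
It remains to treat a started member $Z$, whether it was started now or earlier. Since $\tp(Z)<\ell$, each call made by $\Adv(Z,a+R_\ell)$ has
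\[
\tau_Z+2R_{\tp(Z)}\le\tau_Z+R_\ell<b .
\]
So this call satisfies (b) and (c), by the two facts proved above about $Z$. It satisfies (a) by the last case, or by the previous call at level $\tp(Z)$ in that region. When $\Adv$ returns, $Z$ is finished or $\tau_Z\ge a+R_\ell$. This proves the claim.

\paragraph{The recursive calls.}
Both recursive calls inherit (b) and (c) by \eqref{eq:nest}. The first inherits (a), and its conclusion is (a) for the second. If both are made, the conclusion of the second is the one we need.

Otherwise, at one of the two tests, $X$ has no item below level $\ell$. Suppose that $X$ then has an unsettled vertex with distance less than $a+R_\ell$, and let $v$ be one with the least distance. By $(*)$, $d[v]=\dis(v)$. Let $Z$ be the member containing $v$.

If $\low(Z)\ge\ell$, this contradicts the claim for the live call at level $\low(Z)$, by \eqref{eq:nest}. If $\low(Z)<\ell$, then $Z$ is not resting. So $\Find(v)$ is an item of $X$ at level at least $\ell$ that is not resting. All bags of the region are also at level at least $\ell$. Now (c), (i), (ii) and Observation~\ref{obs:cover} give $d[v]\ge a+R_\ell$, a contradiction.
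\end{proof}

\subsection{Time Analysis of the Query}

Each region keeps one list per level, and the starting points of its live calls. By Lemma~\ref{lem:tree}(3), this takes $O(n)$ space in total. Each region also counts its items below its lowest live call. The counter changes by one when an item moves below that level, and by the length of one list when a call begins or ends. So the tests for recursion take constant time. Finished clusters are marked from the leaves upwards, in $O(n)$ total time.

\begin{lemma}[Running time]\label{lem:time}
Algorithm~\ref{alg:query} runs in $O(m)$ time.
\end{lemma}

\begin{proof}
Put $\sigma(Y)=\spr(Y)/R_{\base(Y)}$. By Lemma~\ref{lem:tree}(4), $\sum_Y\sigma(Y)=O(m)$. There are $O(n)$ items, and they make $O(n)$ downward moves by Lemma~\ref{lem:tree}(3).

\paragraph{Releasing bags.}
Releasing the bag of $Y$ scans $x_Y$ vertices and makes at most $x_Y$ insertions. It happens at most once, while a call $\Win(X,\base(Y)+1,a)$ is live and $\beta(Y)<a+4R_{\base(Y)}$. At that time $Y$ has an unsettled vertex, whose distance is at least $a$ by Lemma~\ref{lem:correct}(a). By Lemma~\ref{lem:ds}, $Y$ also has a vertex with distance less than
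\[
\beta(Y)-R_{\tp(Y)-1}\le\beta(Y)-8x_YR_{\base(Y)} .
\]
Hence $\sigma(Y)\ge4x_Y$. So all releases together scan $O(m)$ vertices, and there are $O(m)$ insertions in total.

\paragraph{Scanning items.}
Say that a call \emph{sees} an item if the item is at the level of the call when one of its two loops begins. The calls of one region at level $\ell$ begin at points at least $R_\ell$ apart. By Lemma~\ref{lem:correct}(a), a call made while a cluster $Y\subseteq X$ is unfinished has $a\le\max_Y\dis$. We bound the number of calls that see an item in three situations.
\begin{itemize}
\item \emph{At its initial level $\tp(Y)$.} The cluster $Y$ was expanded because it was due, or because it was started. In both cases the calls that see the item have $a\ge\min_Y\dis-2R_{\tp(Y)}$. At most one of them begins after $Y$ is finished, as a bag is then deleted. So there are $O(1+\sigma(Y))$ such calls.
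\item \emph{At a lower level $\ell$, and not started.} The item moved there during a call $\Win(X,\ell+1,a')$, with key less than $a'+4R_\ell$. The calls that see it have $a\ge a'$. If it is a cluster, it has an unsettled vertex with distance less than $a'+4R_\ell$, so $a<a'+4R_\ell$. If it is a bag, it leaves the level at the first call with $a\ge a'+2R_\ell$, if not before. So there are at most four such calls per level.
\item \emph{As a started cluster $Z$.} The calls that see it have $\min_Z\dis-2R_{\low(Z)}\le a\le\max_Z\dis$. So there are $O(1+\sigma(Z))$ of them.
\end{itemize}
In total, items are seen $O(m)$ times.

\paragraph{Counting calls.}
Consider the forest formed by the calls and their recursive calls within the same region. Its roots are the calls made by $\Adv$. The clock of a head $X$ starts at $\min_X\dis-R_{\tp(X)}$ or later. So $X$ has $O(1+\sigma(X))$ root calls, and there are $O(m)$ roots.

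A call at level $\ell$ that is not a root is made when there is an item at level $\ell$ or below. If it sees no item, it recurses. So the forest has $O(m)$ leaves, and therefore $O(m)$ nodes with two children.

During a call at level $\ell$ with exactly one child, the region goes from having an item below $\ell$ to having none. The reverse change happens only when an item moves from level $\ell$ to level $\ell-1$. So these calls are no more numerous than the downward moves, and there are $O(m)$ calls in all.

\paragraph{Total.}
$\Chk$ is invoked once per insertion, at most once per new item, and at most once each time an item is seen. Apart from moves, releases and nested checks, each invocation makes $O(1)$ steps and data structure operations. Each edge is relaxed once. With Lemma~\ref{lem:ds}, the total time is $O(m)$.
\end{proof}

The algorithm stops only when $V$ is finished. So Lemmas~\ref{lem:correct} and~\ref{lem:time} prove Lemma~\ref{lem:query}, and with it Theorem~\ref{thm:main}.

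\appendix
\section{Missing Proofs}

\subsection{Rough Balancing}\label{app:rough}

\begin{proof}[Proof of Lemma~\ref{lem:rough}]
Apply Theorem~\ref{thm:scc} to the edges sorted by $w$. Let $h(X)$ be the weight of the edge that creates node $X$. It is positive because there is no zero-weight cycle, and it does not decrease towards the root. The edges inserted before $X$ is created induce an acyclic graph on the children of $X$. Order the children topologically in this graph. Assigning each edge to the lowest common ancestor of its ends, we can do this for all nodes in $O(m)$ time.

List the vertices from left to right. Let $\varphi$ be zero at the first vertex, and let it increase from each vertex to the next by the value of $h$ at their lowest common ancestor. Put $a=2Nw-\nabla\varphi$.

Let $e=(u,v)$ have lowest common ancestor $X$, and put $\mu_e=\max\{w_e,h(X)\}$. Then
\[
h(X)\le|\varphi(v)-\varphi(u)|\le Nh(X).
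\]
If $u$ precedes $v$, this gives $\mu_e\le a_e\le3N\mu_e$. Otherwise $e$ was not inserted before the edge creating $X$, so $w_e\ge h(X)$. Then $Nw_e\le a_e\le2Nw_e$, and again $\mu_e\le a_e\le3N\mu_e$.

There is a simple path from $v$ to $u$ inside $X$ whose edges $e'$ have $w_{e'}\le h(X)$. Each of them has $\mu_{e'}\le h(X)\le a_e$, and so $a_{e'}\le3Na_e$.
\end{proof}

\subsection{The Linear Order}\label{app:order}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
Ignore directions. Let $r_1$ be the least weight, and let $r_{j+1}$ be the least weight that is at least $2r_j$. An edge has \emph{scale} $j$ if its weight lies in $[r_j,2r_j)$. A \emph{$j$-component} is a connected component of the edges of scale at most $j$. The $0$-components are the singletons.

Let $T$ be a minimum spanning tree, with vertices numbered in depth-first preorder. Every $j$-component $X$ induces a subtree $T[X]$. Order $X$ by concatenating the orders of the $(j-1)$-components inside it, sorted by their least preorder number. Then every component is an interval that begins with its least-numbered vertex. Let $\lambda_i=r_j$ for the least $j$ such that $v_i$ and $v_{i+1}$ lie in one $j$-component. Kruskal's algorithm with linked lists computes all this in $O(m\log m)$ time.

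(1) The ends of an edge of scale $j$ lie in one $j$-component, which is an interval. So all links between them weigh at most $r_j$.

(2) Put $D(X)=\sum_{e\in T[X]}|\nabla z(e)|$. Let the $j$-component $X$ consist of the $(j-1)$-components $X_1,\dots,X_p$, in order, with first vertices $u_1,\dots,u_p$. The depth-first tour of $T[X]$ meets these vertices in this order and uses each edge twice. So $\sum_i|z(u_{i+1})-z(u_i)|\le2D(X)$. The value of $z$ at the last vertex of $X_i$ is within $D(X_i)$ of $z(u_i)$.

Hence the links of weight $r_j$ inside $X$ contribute at most $3D(X)/r_j$ to the sum. An edge $e\in T$ of scale $j$ appears in one $D(X)$ for each $j'\ge j$. Its total coefficient is at most $3\sum_{j'\ge j}1/r_{j'}\le6/r_j\le12/c_e$.
\end{proof}

\subsection{Proof of the Data Structure}\label{app:ds}

\begin{proof}[Proof of Lemma~\ref{lem:ds}]
Give the vertices new positions by a depth-first traversal of the cluster tree that visits $\sm(Y)$ first. Clusters are again intervals. Cut the positions into \emph{blocks} of $g=\lceil\log m\rceil^2$ consecutive positions.

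Each block stores its active positions, and the positions at which a closed cluster begins. We keep each such set in a tree of constant depth whose nodes are bit vectors of about $\frac12\log m$ bits. With a lookup table of size $O(\sqrt m)$, updates and predecessor and successor searches within a block take constant time.

\paragraph{Closed clusters.}
Each block has a handle to the closed cluster containing its first position. So $\Find(v)$ needs one predecessor search, and the handle if the search fails. Each closed cluster keeps a Fibonacci heap of the blocks contained in it, keyed by their least label.

On $\Open(Y)$, the larger child inherits the handle and the heap of $Y$. We redirect the blocks that begin in $\sm(Y)$, and delete from the heap the blocks that meet $\sm(Y)$. Those contained in $\sm(Y)$ go into a new heap. A position can fall in the smaller child at most $\log n$ times, and a block that is split leaves the heaps for good. So all openings take $O(n+\lceil n/g\rceil\log^2n)=O(n)$ time.

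\paragraph{Parking.}
Call two active vertices $u,u'$ \emph{consecutive} if they lie in the same block and the same closed cluster, $u$ comes first, and no active vertex lies between them. Let $Y$ be their lowest common ancestor, so that $u\in\sm(Y)$. We maintain
\begin{equation}\label{eq:stair}
d[u]\le d[u']+R_{\tp(Y)-1}\qquad\text{for all consecutive $u,u'$.}
\end{equation}
Opening a cluster creates no new consecutive pair.

$\Ins(v)$ updates the least label of the block, with a decrease-key if the block is in a heap, and makes $v$ active. If $v$ and its successor violate \eqref{eq:stair}, it parks $v$ at their lowest common ancestor. This can happen only if $v$ was not active before, so the old active set is restored. Otherwise, as long as the predecessor of $v$ and $v$ violate \eqref{eq:stair}, it parks the predecessor at their lowest common ancestor. In both cases \eqref{eq:stair} holds again. Each parking takes constant time and is paid for by the insertion that made the vertex active.

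\paragraph{Approximate minima.}
At most two blocks meet $Z$ without being contained in it. In each of them take the first active vertex of $Z$, if there is one. Let $q(Z)$ be the least of their labels and the minimum of the heap of $Z$.

A vertex in a block of the heap has label at least $q(Z)$. For an active vertex $v$ in another block, apply \eqref{eq:stair} along the active vertices of $Z$ from the first one in that block to $v$. Different consecutive pairs have different lowest common ancestors. So $d[v]\ge q(Z)-\theta(Z)$, where $\theta(Z)$ is the sum of $R_{\tp(Y)-1}$ over the internal clusters $Y\subseteq Z$.

Finally, $\theta(Z)\le R_{\tp(Z)}$ by induction. It holds for singletons. The children of an internal cluster $Z$ are ready at level $\base(Z)$, so
\[
\theta(Z)\le R_{\tp(Z)-1}+2R_{\base(Z)}\le R_{\tp(Z)} .\qedhere
\]
\end{proof}

\end{document}
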